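\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\T{\mathbb T}
\def\KK{\mathbb K}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\J{\mathcal J}
\def\U{\mathcal U}
\def\V{\mathcal V}
\def\hh{\mathfrak h}
\def\kk{\mathfrak k}
\def\jj{\mathfrak j}
\def\bk{\mathbf k}
\def\tM{\tilde M}
\def\tf{\tilde f}
\def\hG{\hat\Gamma}
\def\e{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Anosov diffeomorphisms with constant periodic data]
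{Smooth classification of Anosov diffeomorphisms with constant periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a $C^\infty$ Anosov diffeomorphism of an arbitrary closed manifold
such that all periodic orbits have the same Lyapunov exponents. We show that a
finite cover of the manifold is diffeomorphic to a nilmanifold, and that on this
cover $f$ is $C^\infty$ conjugate to an iterated skew product of hyperbolic toral
automorphisms. In particular, $f$ is topologically conjugate to an affine map of
an infranilmanifold, and skew products of the type found by de la Llave account
for every failure of periodic data rigidity of an Anosov automorphism among
$C^\infty$ diffeomorphisms. No assumption is made on irreducibility,
multiplicities, or bunching.
\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic automorphisms of tori, nilmanifolds and their finite quotients are the
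algebraic models of uniformly hyperbolic dynamics, and a central task of the
subject is to recognize them. Recall that a diffeomorphism $f$ of a closed
connected manifold $M$ is {\em Anosov} if $TM=E^s\oplus E^u$, where $E^s$ and
$E^u$ are continuous invariant subbundles contracted at a uniform exponential rate
by $Df$ and $Df^{-1}$ respectively. An old conjecture says that every such $f$ is
topologically conjugate to an algebraic model. This is known when $M$ is an
infranilmanifold \cite{F,M}, in codimension one \cite{F,N}, and under a pinching
condition on the spectrum \cite{BM}.

The conjugacy is rarely differentiable, and the first obstructions are found at
periodic points. We say that $f$ has {\em constant periodic exponents} if there
are numbers $\chi_1,\dots,\chi_d$, where $d=\dim M$, such that the eigenvalues of
$D_pf^n$ have moduli $e^{n\chi_1},\dots,e^{n\chi_d}$ whenever $f^np=p$. Every
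algebraic model has this property. The rigidity problem asks to what extent such
periodic data characterize the models.

For diffeomorphisms of tori much is known. Suppose that $D_pf^n$ is always
conjugate to $L^n$, where $L$ is the automorphism homotopic to $f$. Then $f$ is
smoothly conjugate to $L$ in dimension two \cite{LM,L1} and in several conformal
situations \cite{L2,KS1}. Extending \cite{G}, Gogolev, Kalinin and Sadovskaya
\cite{GKS} obtained a $C^{1+\text{H\"older}}$ conjugacy when $f$ is close to an
irreducible $L$ with at most two eigenvalues of each modulus. DeWitt and Gogolev
\cite{DG} removed the closeness assumption, and Wang \cite{W} recently treated all
irreducible $L$. By \cite{KSW}, these conjugacies are $C^\infty$ if $f$ is. There
are also results for weakly irreducible automorphisms \cite{KS3} and for certain
nilmanifold automorphisms with simple spectrum \cite{D,DG}.

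For reducible $L$ rigidity can fail. De la Llave \cite{L1} observed that the skew
product
\begin{equation}\label{llave}
f(x,y)=(L_1x,\;L_2y+\varphi(x)),\qquad (x,y)\in\T^2\times\T^2,
\end{equation}
has the periodic eigenvalues of $L_1\times L_2$, but need not be $C^1$ conjugate
to it. See \cite{G,GL} for the study of diffeomorphisms near these examples.

This leaves two questions. Do constant periodic data force the manifold and the
topological dynamics to be algebraic? And what are all diffeomorphisms with the
periodic data of a general automorphism? We answer both for $C^\infty$
diffeomorphisms.

To state the result we generalize \eqref{llave}. Let $N$ be a simply connected
nilpotent Lie group, $\Gamma$ a lattice in $N$, and $L$ a hyperbolic automorphism
of $N$ with $L(\Gamma)=\Gamma$. A series
$$N=K_0\supset K_1\supset\dots\supset K_t=\{e\}$$
of connected $L$-invariant subgroups is {\em admissible} if
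$[N,K_j]\subset K_{j+1}$ and $\Gamma\cap K_j$ is a lattice in $K_j$ for each $j$.
A map $F:N\to N$ is {\em triangular}, with linear part $L$, if
$F(x)=L(x)\psi(x)$, where $\psi:N\to N$ is $C^\infty$ and, for some admissible
series,
\begin{equation}\label{triangular}
\psi(\gamma x)=\psi(x)\ \text{ for }\gamma\in\Gamma,\qquad
\psi(xk)\in\psi(x)K_{j+1}\ \text{ for }k\in K_j .
\end{equation}
We use the same word for the induced map of $\Gamma\backslash N$. The manifolds
$M_j=\Gamma\backslash N/K_j$ form a tower of principal torus bundles, and $F$
induces a diffeomorphism of each of them. On the fibers of $M_{j+1}\to M_j$ it acts
by a fixed hyperbolic automorphism followed by a translation that depends on the
base point. In a left-invariant frame $DF$ is block triangular, with the same
diagonal blocks as $L$. Hence a triangular diffeomorphism is Anosov, and at a point
of period $n$ its return map has the eigenvalues of $L^n$. Our main result is the
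converse.

\begin{theorem}\label{main}
Let $f$ be a $C^\infty$ Anosov diffeomorphism of a closed connected manifold $M$
with constant periodic exponents. Then $f$ lifts to a finite normal cover of $M$,
and the lift is $C^\infty$ conjugate to a triangular diffeomorphism of a
nilmanifold. If $\pi_1(M)$ is nilpotent, no cover is needed.
\end{theorem}

Transitivity is not assumed, and the numbers $\chi_i$ are not assumed to come from
an automorphism. The first consequence is the classification conjecture for this
class. Unlike the condition in \cite{BM}, the hypothesis holds for every algebraic
model.

\begin{corollary}\label{top}
A $C^\infty$ Anosov diffeomorphism with constant periodic exponents is
topologically conjugate to a hyperbolic affine map of an infranilmanifold with the
same exponents.
\end{corollary}

On tori, one only has to iterate de la Llave's construction.

\begin{corollary}\label{tori}
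If $f$ is as in Theorem \ref{main} and $\pi_1(M)$ is abelian, then $f$ is
$C^\infty$ conjugate to a diffeomorphism of $\T^{d_1}\times\dots\times\T^{d_t}$ of
the form
$$(x_1,\dots,x_t)\mapsto
\bigl(L_1x_1,\;L_2x_2+\varphi_2(x_1),\;\dots,\;
L_tx_t+\varphi_t(x_1,\dots,x_{t-1})\bigr),$$
where the $L_j$ are irreducible hyperbolic automorphisms and the $\varphi_j$ are
$C^\infty$ maps to $\T^{d_j}$.
\end{corollary}

In particular, Anosov diffeomorphisms of exotic tori \cite{FJ} never have constant
periodic exponents. If the eigenvalues themselves are constant, the cover is
unnecessary, and irreducible data determine the manifold.

\begin{corollary}\label{eigen}
Let $f$ be a $C^\infty$ Anosov diffeomorphism of a closed connected manifold $M$.
Suppose that there is a matrix $\Lambda$ such that $D_pf^n$ and $\Lambda^n$ have the
same characteristic polynomial whenever $f^np=p$. Then $f$ is $C^\infty$ conjugate
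to a triangular diffeomorphism. If $\Lambda\in GL(d,\Z)$ is irreducible, then $M$
is diffeomorphic to $\T^d$ and $f$ is $C^\infty$ conjugate to an automorphism.
\end{corollary}

The approach of \cite{GKS} starts from a topological conjugacy and improves its
regularity along H\"older foliations. Here no conjugacy is available at the outset.
The main new step is to show, without any bunching, that constant exponents force
the existence of $C^\infty$ invariant subbundles. It uses derivatives of
arbitrarily high order, and we make no claim in low regularity. We prove
Theorem~\ref{main} in Section~2 and the corollaries in Section~3.

\section{Proof of Theorem \ref{main}}

\subsection{Notation and outline of the proof}
Throughout, smooth means $C^\infty$ and $f$ is as in Theorem \ref{main}. We refer
to \cite{KH} for standard facts on hyperbolic systems, including the Liv\v{s}ic
Theorem.

\begin{lemma}\label{mixing}
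The map $f$ is topologically mixing and preserves a volume. In particular, all
stable and unstable leaves are dense.
\end{lemma}

\begin{proof}
Let $a$ and $-b$ be the sums of the positive and of the negative exponents. On each
basic set $\Omega$ the logarithm of the unstable Jacobian is cohomologous to $a$.
By \cite[Chapter 4]{Bo}, $h_{top}(f|\Omega)\le a$, with equality exactly when
$\Omega$ is an attractor. Likewise $h_{top}(f|\Omega)\le b$, with equality exactly
when $\Omega$ is a repeller. Attractors and repellers exist, so $a=b$ and every
attractor is a repeller. Such a set is open and closed, hence equal to $M$. Thus
$f$ is transitive, and it is mixing since $M$ is connected. As $a=b$, the
Liv\v{s}ic Theorem gives an invariant volume.
\end{proof}

A {\em cocycle} is a H\"older real vector bundle $V$ over $M$ with a H\"older
automorphism $A$ covering $f$. It is smooth if $V$ and $A$ are. {\em All cocycles
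in this paper have constant periodic exponents.} This class contains $TM$ and is
closed under sums, tensor products, duals and extensions. A {\em morphism} is a
continuous bundle map intertwining two cocycles. An {\em eigensection} of exponent
$\chi$ is a continuous section $v$ with $Av=e^\chi v\circ f$, that is, a morphism
from the constant cocycle $\R_\chi=(M\times\R,e^\chi)$. A smooth cocycle is
{\em conformal} if $A$ multiplies the norm of some smooth inner product by a
constant $e^\chi$. A nonzero smooth cocycle is {\em simple} if it has no smooth
invariant subbundles other than $0$ and $V$.

The following lemma collects known results.

\begin{lemma}\label{basic}
Let $V$ be a cocycle.
\begin{enumerate}
\item[(a)] There is a H\"older invariant splitting $V=\bigoplus V^\chi$ such that
$\|A^n|V^\chi\|\le C_\e e^{\chi n+\e|n|}$ for all $n\in\Z$ and $\e>0$.
\item[(b)] An invariant subbundle that is measurable with respect to volume agrees
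a.e.\ with a H\"older subbundle $U=\bigoplus (U\cap V^\chi)$. A measurable morphism
agrees a.e.\ with a H\"older one. A morphism between cocycles with no common
exponent is zero.
\item[(c)] Continuous invariant subbundles and morphisms are preserved by the stable
and unstable holonomies of the bundles $V^\chi$. Hence morphisms have constant rank,
and continuous invariant subbundles of constant cocycles are constant.
\item[(d)] If $V=V^\chi\ne0$, then $V$ has a nonzero H\"older invariant subbundle
with a H\"older inner product whose norm is multiplied by $e^\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The splitting in (a) is given by \cite[Theorem 1.2]{DG}, applied through a Markov
coding, and the estimate by \cite[Theorem 1.3]{K}. A measurable invariant subbundle
splits as in (b) by the Oseledets Theorem, and its pieces are H\"older by
\cite[Theorem 3.3 and Corollary 3.8]{KS2}. Each $V^\chi$ has subexponential
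distortion. So it has holonomies \cite[Proposition 4.2]{KS2}, and the limit formula
defining them shows that they preserve H\"older invariant subbundles. The statements
on morphisms follow by considering graphs, since any two points are joined by a path
made of stable and unstable arcs. Part (d) follows from \cite[Theorem 3.9]{KS2} and
the Liv\v{s}ic Theorem.
\end{proof}

A continuous section or subbundle is {\em $u$-smooth} if it is $C^\infty$ along the
unstable leaves, with uniformly bounded derivatives of each order. We define
{\em $s$-smooth} similarly. By Journ\'e's Lemma \cite{J}, an object with both
properties is smooth.

The proof consists of four propositions. The first one is analytic.

\begin{proposition}\label{subbundle}
Every nonzero smooth cocycle has a nonzero smooth invariant subbundle which is
conformal.
\end{proposition}

The second is an analog of Engel's Theorem and produces foliations.

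\begin{proposition}\label{foliations}
There are smooth invariant foliations $\G_0\supset\G_1\supset\dots\supset\G_r$,
where $\G_0$ has the single leaf $M$ and $\G_r$ is the foliation by points, such
that each cocycle $Q_i=T\G_i/T\G_{i+1}$ is simple and conformal.
\end{proposition}

These foliations determine the topology of $M$, and then the conjugacy is built by
induction on their leaf spaces.

\begin{proposition}\label{group}
The universal cover of $M$ is diffeomorphic to $\R^d$, every lift of $f^n$,
$n\ne0$, has exactly one fixed point, and $\pi_1(M)$ is virtually nilpotent.
\end{proposition}

\begin{proposition}\label{nilpotent}
If $\Gamma=\pi_1(M)$ is nilpotent, then $f$ is smoothly conjugate to a triangular
diffeomorphism. Its linear part can be taken to extend the automorphism of $\Gamma$
induced by any given lift of $f$.
\end{proposition}

Theorem \ref{main} follows. Indeed, the largest nilpotent normal subgroup of
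$\pi_1(M)$ is characteristic and has finite index. So $f$ lifts to the corresponding
cover, and Proposition \ref{nilpotent} applies to the lift.

\subsection{Proof of Proposition \ref{subbundle}}
The proof is based on the following lemma, which we prove at the end of this
subsection. For line bundles it reduces to Journ\'e's Lemma.

\begin{lemma}\label{key}
Let $S$ be an $s$-smooth invariant subbundle of a smooth cocycle $V$. Suppose that
$V$ has a nowhere zero $u$-smooth section with values in $S$. Then $S$ contains a
nonzero smooth invariant subbundle.
\end{lemma}

We begin with an estimate. Choose a metric in which
$\|Df^{-1}|E^u\|<e^{-\lambda}<1$, scaled so that the closed unit balls
$B^u(x)\subset W^u(x)$ are small discs. For a section $s$ of a smooth cocycle $V$
along an unstable leaf put $Ps=As\circ f^{-1}$. We write $\|\cdot\|_l$ for the $C^l$
norm on the relevant unit ball. If $\kappa$ exceeds all exponents of $V$, the
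$k$-jet of $s$ at $x$ vanishes, and $l>k$, then on $B^u(f^nx)$
\begin{equation}\label{decay}
\|P^ns\|_l\le C_l\,e^{(\kappa-(k+1)\lambda)n}\,\|s\|_l ,\qquad n\ge0 .
\end{equation}
Indeed, the derivatives of $f^{-n}$ of positive order along the leaves are
$O(e^{-\lambda n})$. So by Taylor's formula the derivatives of $s\circ f^{-n}$ of
order at most $l$ are $O(e^{-(k+1)\lambda n}\|s\|_l)$. A derivative of order $j$ of
$A(f^{-1}y)\cdots A(f^{-n}y)$ is a sum of at most $n^j$ products, each made of at
most $j+1$ undifferentiated blocks and at most $j$ bounded factors. It is
$O(e^{\kappa n})$ by Lemma~\ref{basic}(a). Note that \eqref{decay} uses $s$ only on
the ball of radius $e^{-\lambda n}$.

\begin{lemma}\label{extreme}
An eigensection of a smooth cocycle is $u$-smooth if its exponent is the largest
exponent of the cocycle, and $s$-smooth if it is the smallest.
\end{lemma}

\begin{proof}
Let $v$ have the largest exponent $\chi$. Choose uniformly smooth sections $s_x$
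over $B^u(x)$ with $s_x(x)=v(x)$, and put $v_n=e^{-\chi n}P^ns_{f^{-n}x}$. By
\eqref{decay} with $k=0$ and $\kappa$ close to $\chi$, the norms
$\|v_{n+1}-v_n\|_l$ decay exponentially. Since $v$ is H\"older,
$v_n-v=e^{-\chi n}P^n(s_{f^{-n}x}-v)$ tends to zero uniformly. The second statement
follows by reversing time.
\end{proof}

We now deduce the proposition from Lemma \ref{key}. We may assume that $V$ is
simple. Since morphisms have constant rank, smooth cocycles and smooth morphisms
form a rigid abelian tensor category. The endomorphisms of the unit object are
constants, and passing to the fiber at a point is an exact faithful tensor functor.
By \cite[Theorem 2.11]{DM}, this is the category of finite-dimensional
representations of an affine group scheme over $\R$. In characteristic zero, tensor
products of semisimple representations are semisimple (Chevalley). Hence
$$\mathcal W=(\Lambda^qV)^{\otimes2}$$
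is a direct sum of simple cocycles. Here we take $q$ to be the rank of the bundle
$V^{top}$ of largest exponent in $V$.

The largest exponent $\chi$ of $\mathcal W$ is carried by the line bundle
$(\Lambda^qV^{top})^{\otimes2}$, which has an invariant orientation. By the
Liv\v{s}ic Theorem it is spanned by an eigensection $v$. As $\chi$ has multiplicity
one, $v$ lies in one simple summand $\mathcal W_1$. Let
$\ell:\mathcal W_1\to\R_\chi$ be the morphism with $\ell(v)=1$. By
Lemma~\ref{extreme}, applied to $\mathcal W_1$ and its dual, $v$ is $u$-smooth and
$\ell$ is $s$-smooth. The graph $S\subset\mathcal W_1\oplus\R_\chi$ of $\ell$
contains the section $(v,1)$, so it contains a nonzero smooth invariant subbundle.
This subbundle projects onto $\mathcal W_1$ by simplicity, and therefore equals $S$.
Thus $\ell$ is smooth, its kernel is zero, and $\mathcal W_1=\R v$. It follows that
$V^{top}$ is smooth, so $V=V^{top}$.

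Now take the subbundle and the inner product given by Lemma \ref{basic}(d). The
inverse of the inner product is an eigensection of $\Sym^2V$. This cocycle has only
one exponent, so the eigensection is smooth by Lemma \ref{extreme}. Hence the
subbundle and the inner product are smooth, as required.

\medskip
It remains to prove Lemma \ref{key}. We first show that a section which is very
close to an invariant subbundle is very close to a $u$-smooth part of it. The
finite-dimensional spaces of sections used below are analogous to the polynomials in
the theory of non-stationary normal forms \cite{GK}.

\begin{lemma}\label{core}
Let $U$ be a continuous invariant subbundle of a smooth cocycle $V$. There are a
$u$-smooth invariant subbundle $U^u\subset U$ and constants $C,\kappa,k$ with the
following property. If $n\ge0$ and $s$ is a smooth section over the ball of radius
$e^{-\lambda n}$ about $x$ in $W^u(x)$, then
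\begin{equation}\label{ineq}
\dist(s(x),U^u)\le C\bigl(e^{2\kappa n}\sup\dist(s,U)+e^{-n}\|s\|_{k+1}\bigr),
\end{equation}
where the supremum and the norm are taken over that ball.
\end{lemma}

\begin{proof}
Take $\kappa$ larger than the absolute values of all exponents of $V$, put
$\rho=\kappa+1$, and take $k$ with $(k+1)\lambda\ge2\kappa+2$. The factor in
\eqref{decay} is then at most $C_le^{-(\rho+1)n}$.

Let $\J$ be the bundle of $k$-jets of sections of $V$ along unstable leaves. The
bundle of full $k$-jets is a smooth cocycle, being an iterated extension of the
cocycles $\Sym^jT^*M\otimes V$. Since $\J$ is its quotient by a continuous invariant
subbundle, $\J$ is a cocycle. We denote the action on it by $P$ as well. Write
$\J=\J^+\oplus\J^-$, where $\J^+$ carries the exponents $\ge-\rho$ and $\J^-$ the
others. Choose linear maps $\tau_x$ which extend jets at $x$ to smooth sections over
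$B^u(x)$ and depend continuously on $x$ in each $C^l$ norm. For $\xi\in\J_x^+$ put
$$\Sigma_x\xi=\lim_{n\to\infty}P^n\tau P^{-n}\xi .$$
The sections $(P\tau-\tau P)\xi'$ have zero $k$-jet, and
$\|P^{-n}|\J^+\|=O(e^{(\rho+\e)n})$. So by \eqref{decay} the limit exists in every
$C^l$ norm, uniformly in $x$. The section $\Sigma_x\xi$ has jet $\xi$, and
$P\Sigma=\Sigma P$. This identity extends $\Sigma_x\xi$ to the whole leaf.

We claim that $\Sigma_x(\J_x^+)$ is the space of all smooth sections $s$ over
$W^u(x)$ such that
\begin{equation}\label{growth}
\|P^{-n}s\|_{k+1}=O(e^{(\rho+\e)n})\ \text{ on }B^u(f^{-n}x)
\quad\text{for every }\e>0 .
\end{equation}
Sections $\Sigma_x\xi$ clearly satisfy \eqref{growth}. Conversely, \eqref{growth}
forces the jet of $s$ to lie in $\J^+$, so we may assume that it is zero. Applying
\eqref{decay} to $P^{-j}s=P^n(P^{-n-j}s)$ and letting $n\to\infty$, we see that $s$
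vanishes on $f^j(B^u(f^{-j}x))$ for every $j$. This proves the claim. If
$y\in W^u(x)$, then $B^u(f^{-n}y)\subset f(B^u(f^{-n-1}x))$ for large $n$. Hence the
space $\Sigma_x(\J_x^+)$ depends only on the leaf.

Let $\mathcal R_x$ be the space of $\xi\in\J^+_x$ such that $\Sigma_x\xi$ takes
values in $U$ on the whole leaf. The set $\mathcal R\subset\J^+$ is closed and
invariant, so $\dim\mathcal R_x$ is upper semicontinuous. This dimension is constant
on unstable leaves, which are dense, and so it is constant. Thus $\mathcal R$ is a
continuous invariant subbundle. Let $U^u$ be its image under the evaluation morphism
$\J\to V$. It has constant rank, and along each leaf it is spanned by the sections
$\Sigma_x\xi$ with $\xi\in\mathcal R_x$. Hence it is $u$-smooth.

If $\xi\in\J^+_x$ is a unit vector orthogonal to $\mathcal R_x$, then $\Sigma_x\xi$
leaves $U$ somewhere. By compactness, it does so by a definite amount within a
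bounded distance from $x$. Applying a fixed power of $P$, we obtain
\begin{equation}\label{lower}
\dist(\xi,\mathcal R_x)\le C\sup_{B^u(x)}\dist(\Sigma_x\xi,U)
\quad\text{for all }\xi\in\J_x^+ .
\end{equation}

Now let $s$ be as in the statement, let $\xi^++\xi^-$ be its jet at $x$, and put
$s'=s-\Sigma_x\xi^+$. Then
$$P^ns'=\tau P^n\xi^-+P^n(s'-\tau\xi^-)
+\sum_{j=0}^{n-1}P^{n-j-1}(P\tau-\tau P)P^j\xi^- .$$
Since $\|P^j|\J^-\|=O(e^{-\rho j})$, estimate \eqref{decay} gives
$$\|P^ns-\Sigma P^n\xi^+\|_0\le Ce^{-\rho n}\|s\|_{k+1}.$$
Using \eqref{lower} at $f^nx$ and evaluating at this point, we get
$$\dist(A^ns(x),U^u)\le
C\bigl(e^{\kappa n}\sup\dist(s,U)+e^{-\rho n}\|s\|_{k+1}\bigr).$$
Applying $A^{-n}$ yields \eqref{ineq}.
\end{proof}

Reversing time gives an $s$-smooth invariant subbundle $U^s\subset U$ with the
corresponding property.

\begin{proof}[Proof of Lemma \ref{key}]
We interpolate on a grid of leaves, as in \cite{J}, but find the polynomial by
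counting dimensions, as in Pad\'e approximation.

Fix a point $p$ and smooth coordinates $(X,Y)\in\R^a\times\R^b$ centered at $p$ in
which $E^u(p)=\R^a\times0$ and $E^s(p)=0\times\R^b$. Identify $V$ with $\R^m$ near
$p$, and let $\Delta_r=\{|X|\le r,\ |Y|\le r\}$. Call a continuous subbundle $U$
{\em approximable} if for every $T$ there are $c>1$ and smooth sections $s_r$ over
$\Delta_{cr}$, defined for all small $r$, such that
\begin{equation}\label{approx}
\max_{\Delta_r}|s_r|=1,\qquad \|s_r\|_{C^l}=O(r^{-l})\ \text{ for each }l,\qquad
\sup\dist(s_r,U)=O(r^T).
\end{equation}

If an invariant subbundle $U$ is approximable, so is $U^u$. Indeed, given $T$, put
$\Theta=\max\{T+k+1,\,2/\lambda\}$ and take sections satisfying \eqref{approx} with
$T+2\kappa\Theta$ in place of $T$. Let $n=\lceil\Theta|\log r|\rceil$ and $1<c'<c$.
Since $e^{-\lambda n}\le r^2$, we can apply \eqref{ineq} at each point of
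$\Delta_{c'r}$, and it gives $\dist(s_r,U^u)=O(r^T)$ there. The same holds for
$U^s$.

The sequence $S\supset S^u\supset(S^u)^s\supset\cdots$ stabilizes at an invariant
subbundle which is $u$-smooth and $s$-smooth, hence smooth. The zero bundle is not
approximable. So it suffices to show that $S$ is approximable.

Rescale the coordinates by $1/r$. Since $E^u$ and $E^s$ are H\"older and the leaves
are uniformly smooth, there is $\beta\in(0,1/2]$ such that the local unstable leaves
meeting $\Delta_2$ become graphs $Y=g(X)$, $|X|\le3$, with
\begin{equation}\label{flat}
|D^jg|=O(r^{\beta j})\quad\text{for all }j\ge1,
\end{equation}
and similarly for the stable leaves. Let $S_0\subset S$ be the line bundle spanned
by the given $u$-smooth section. The orthogonal projection $\Pi_0$ onto
$S_0^\perp$ satisfies the bounds \eqref{flat} along unstable leaves, and the
projection $\Pi$ onto $S^\perp$ satisfies them along stable leaves.

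Given $T$, fix an integer $j_0\ge T/\beta$. Choose $D$ so large that, with
$E=D+j_0$,
\begin{equation}\label{count}
m\binom{D+a}{a}\binom{D+b}{b}>(m-1)\binom{E+a}{a}\binom{E+b}{b}.
\end{equation}
Choose sets $\mathcal X$ and $\mathcal Y$ of $\binom{E+a}a$ and $\binom{E+b}b$ points
in the unit balls of $\R^a$ and $\R^b$ on which no nonzero polynomial of degree at
most $E$ vanishes identically. By Taylor's formula, any smooth function $G$ on
$\{|X|\le3\}$ satisfies
\begin{equation}\label{interp}
\sup|G|\le C\bigl(\max_{\mathcal X'}|G|+\sup|D^{E+1}G|\bigr),
\end{equation}
uniformly over all small perturbations $\mathcal X'$ of $\mathcal X$. The same holds
for $\mathcal Y$.

For $(x,y)\in\mathcal X\times\mathcal Y$ let $z_{xy}$ be the intersection of the
local stable leaf of $(x,0)$ and the local unstable leaf of $(0,y)$. It tends to
$(x,y)$ as $r\to0$. Consider $\R^m$-valued polynomials $s$ of degree at most $D$ in
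$X$ and at most $D$ in $Y$. Each condition $s(z_{xy})\in S_0$ consists of $m-1$
linear equations. By \eqref{count}, some $s\ne0$ satisfies all of them. Normalize it
by $\max_{\Delta_1}|s|=1$. Its coefficients are then bounded independently of $r$.

On the unstable leaf of $(0,y)$, $y\in\mathcal Y$, the function $G=\Pi_0s$ has the
form $\sum_{|\alpha|\le D}X^\alpha c_\alpha(X)$, where
$|D^jc_\alpha|=O(r^{\beta j})$ by \eqref{flat}. In a derivative of order $E+1$, more
than $j_0$ differentiations must fall on $c_\alpha$. So $D^{E+1}G=O(r^T)$. As $G$
vanishes at the points $z_{xy}$, \eqref{interp} gives $G=O(r^T)$. Since
$S_0\subset S$, we have $\Pi s=O(r^T)$ on these unstable leaves.

The local stable leaf of any point of $\Delta_2$ meets them at points whose
$Y$-coordinates form a small perturbation of $\mathcal Y$. Along this leaf
$D^{E+1}(\Pi s)=O(r^T)$, for the same reason as before. Hence \eqref{interp} gives
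$\Pi s=O(r^T)$ on $\Delta_2$. Undoing the rescaling, we obtain \eqref{approx} for $S$
with $c=2$.
\end{proof}

\subsection{Proof of Proposition \ref{foliations}}\label{sec:fol}
Recall that the normal bundle of a smooth foliation has a flat connection along the
leaves, the Bott connection. Its parallel sections are the vector fields on the
local leaf spaces.

We start with a remark. Let $\F\subset\F'$ be smooth invariant foliations such that
$Q=T\F'/T\F$ is conformal, with exponent $\chi$. Since $f$ is Anosov, $\chi\ne0$ and
$T\F$ has no zero exponent. The Bott derivative of the inner product is a morphism
$T\F\otimes\Sym^2Q\to\R_{2\chi}$, so it vanishes. Thus in each leaf of $\F'$ the
local leaf spaces of $\F$ are Riemannian manifolds, and $f$ maps them to each other
by homotheties. Their Levi-Civita connections define a smooth invariant connection
on $Q$ along $\F'$. Its curvature is a morphism $\Lambda^2Q\to\Hom(Q,Q)$, which
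vanishes since $2\chi\neq0$. So {\em these local leaf spaces are Euclidean}.

We construct the foliations starting from the smallest one. Suppose that we have
smooth invariant foliations $\F_0\subset\dots\subset\F_i$, where $\F_0$ is the
foliation by points and the successive quotients are simple and conformal. Suppose
that $\nu=TM/T\F_i\ne0$.

\medskip\noindent{\bf A parallel subbundle.}
Conformal subbundles of $\nu$ are exactly the images of smooth positive semidefinite
eigensections $G$ of $\Sym^2\nu$, viewed as maps $\nu^*\to\nu$. We show by induction
on $j\le i$ that there is such a $G\neq0$ which is parallel along $\F_j$. For $j=0$
this is Proposition \ref{subbundle}.

Let $G$ be parallel along $\F_{j-1}$, and let $Q=T\F_j/T\F_{j-1}$ have exponent
$\chi$. In a parallel frame over a plaque of $\F_j$, the section $G$ is a function on
the Euclidean leaf space of $\F_{j-1}$. Its $l$-th derivative $D^lG$ is a smooth
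eigensection of $\Hom(\Sym^lQ,\Sym^2\nu)$ with the same exponent as $G$. The
exponents of this cocycle are those of $\Sym^2\nu$ shifted by $-l\chi$, so $D^lG=0$
for large $l$. Take the largest $l$ with $D^lG\ne0$. Then $D^lG$ is parallel along
$\F_j$.

By compactness of $M$, a straight line with unit velocity $v\in Q$ can be lifted for
all time to a curve in a leaf of $\F_j$, orthogonal to $\F_{j-1}$. In a parallel
frame along this curve, $G$ is a polynomial of degree at most $l$ with positive
semidefinite values. Hence $D^lG(v,\dots,v)$ is positive semidefinite. Its average
over the unit sphere of $Q$ is a nonzero smooth positive semidefinite eigensection,
parallel along $\F_j$. This completes the induction.

\medskip\noindent{\bf An integrable subbundle.}
Among the nonzero conformal subbundles of $\nu$ parallel along $\F_i$, consider
those whose exponent $\chi$ has the largest absolute value, and choose one, $W$, of
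least rank. Any smooth invariant $W'\subset W$ is again parallel, since its second
fundamental form is a morphism $T\F_i\otimes W'\to W/W'$. So $W$ is simple. We claim
that $W$ is integrable on the local leaf spaces of $\F_i$.

Put $\nu_1=W$ and $\nu_{j+1}=\nu_j+[W,\nu_j]$. The bracket induces smooth morphisms
$W\otimes(\nu_j/\nu_{j-1})\to\nu/\nu_j$, where $\nu_0=0$. Hence the $\nu_j$ are
smooth invariant parallel subbundles, and $\nu_j/\nu_{j-1}$ is conformal with
exponent $j\chi$. The sequence stabilizes at an integrable subbundle
$\nu_a\ne\nu_{a-1}$, on whose leaves $W$ is a sub-Riemannian structure. By
Lemma~\ref{basic}(c) its symbol, the graded Lie algebra
$\mathfrak m=\bigoplus\nu_j/\nu_{j-1}$ with the inner product on $\nu_1$, is the same
at all points.

By Morimoto's theorem \cite{Mo}, a sub-Riemannian structure with constant symbol has
a canonical Cartan connection, and in particular a canonical splitting of the
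filtration $(\nu_j)$. We recall the construction in order to see how it depends on
the data. Let $G_0$ be the group of graded isometric automorphisms of
$\mathfrak m$. One considers pairs consisting of a splitting of the filtration and a
$G_0$-connection. Changing the pair by a term in
$\Hom(\mathfrak m,\mathfrak m\oplus\mathfrak g_0)$ of homogeneity $j>0$ leaves the
curvature unchanged in lower homogeneities, and changes it in homogeneity $j$ by the
Spencer differential $\delta$ of that term. The algebraic content of the theorem is
that $\delta$ is injective in positive homogeneities. So there is a unique pair
whose curvature is orthogonal to the image of $\delta$, and it is obtained from any
smooth pair by finitely many differentiations and pointwise linear operations. It
therefore depends smoothly on the leaf. The normalization is homogeneous, so the
pair is also preserved by homotheties, and hence by $f$.

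Thus $\nu_{a-1}$ has a smooth invariant complement in $\nu_a$. This complement is
parallel, since it is defined on the local leaf spaces of $\F_i$, and it is conformal
with exponent $a\chi$. By the choice of $W$ we have $a=1$, which proves the claim.

The preimage of $W$ in $TM$ is tangent to a smooth invariant foliation $\F_{i+1}$.
After finitely many steps $T\F_r=TM$, and we put $\G_i=\F_{r-i}$. \qed

\subsection{Proof of Proposition \ref{group}}\label{sec:group}
Let $\tM$ be the universal cover, $\Gamma$ its deck group, and $\hG$ the group of all
lifts of all iterates of $f$. We write $n(g)=n$ if $g\in\hG$ covers $f^n$. From now
on $m_i$ and $\chi_i$ denote the rank and the exponent of $Q_i$.

\begin{lemma}\label{leafspace}
Let $X_i=\R^{m_0}\times\dots\times\R^{m_{i-1}}$. There are smooth surjective
submersions $q_i=(u_0,\dots,u_{i-1}):\tM\to X_i$ whose fibers are the lifted leaves of
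$\G_i$. The induced action of $\hG$ on $X_{i+1}=X_i\times\R^{m_i}$ has the form
\begin{equation}\label{action}
g(y,a)=\bigl(gy,\;e^{n(g)\chi_i}R_g(y)\,a+c_g(y)\bigr),
\end{equation}
where $R_g:X_i\to O(m_i)$ and $c_g:X_i\to\R^{m_i}$ are smooth.
\end{lemma}

\begin{proof}
We argue by induction, proving in addition that $q_i$ has a smooth section and
simply connected fibers. The case $i=0$ is trivial. Choose a smooth orthonormal frame
of $Q_i$ along the section of $q_i$, and extend it by the flat connection along
$\G_i$ from Section \ref{sec:fol}. In this frame the projection $T\G_i\to Q_i$ is an
$\R^{m_i}$-valued form, closed along the leaves. Integrating it from the section
gives a smooth function $u_i$.

For $a\in\R^{m_i}$ let $Z_a$ be the vector field on $\tM$ that is tangent to $\G_i$,
orthogonal to $\G_{i+1}$, and satisfies $du_i(Z_a)=a$. It is bounded, hence complete.
The time-one maps of the fields $Z_a$ identify each fiber of $q_i$ with the product
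of $\R^{m_i}$ and a level set of $u_i$ in that fiber. So these level sets are
connected and simply connected, and they are the leaves of $\G_{i+1}$. The same maps
extend the section of $q_i$ to a section of $q_{i+1}$. Formula \eqref{action} holds
because $g$ preserves the connection on $Q_i$ and multiplies its norm by
$e^{n(g)\chi_i}$.
\end{proof}

In particular $q_r:\tM\to\R^d$ is a diffeomorphism. Since all $\chi_i\ne0$, formula
\eqref{action} shows inductively that every $g$ with $n(g)\ne0$ has exactly one fixed
point in each $X_i$. It remains to study $\Gamma$.

Let $\Gamma_i$ be the kernel of the action of $\Gamma$ on $X_i$. Let $y\in X_i$ be
fixed by some $g$ with $n(g)>0$. Such points are dense, since periodic points are
dense in $M$. We claim that the group $\Phi_y=\{R_\gamma(y):\gamma\in\Gamma_i\}$ is
finite. For $\gamma\in\Gamma_i$ and $n\ge1$, the fixed point of $\gamma g^n$ in $\tM$
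lies over $y$ and projects to the finite set $\Fix(f^{n\,n(g)})$. Considering the
derivative on $Q_i$ at this point, we see that $R\mapsto\tr(R\,R_g(y)^n)$ takes
finitely many values on $\Phi_y$. It is therefore constant on the identity component
of the closure of $\Phi_y$. Letting $R_g(y)^n\to I$ along a subsequence, we get
$\tr R=m_i$ on this component. So the component is trivial, and the claim follows.

By density, the kernel of $\Gamma_i/\Gamma_{i+1}\to\prod_y\Phi_y$ acts on $X_{i+1}$
by fiberwise translations, so it is abelian. By Jordan's Theorem the groups $\Phi_y$
have abelian normal subgroups of bounded index, and a product of finite groups of
bounded order is locally finite. Thus $\Gamma$ is obtained by finitely many
extensions from abelian and locally finite groups, and so it is elementary amenable.
An elementary amenable group of finite cohomological dimension is virtually solvable
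\cite{HL}, and a solvable Poincar\'e duality group is polycyclic \cite{Bi}. Since $M$
is closed and aspherical, $\Gamma$ is virtually polycyclic, and hence so is $\hG$.

We finish with a fixed point argument (compare \cite{H}). By Mal'cev's Theorem, $\hG$
has a subgroup $\Delta$ of finite index such that $[\Delta,\Delta]$ is nilpotent. Put
$\Gamma'=\Delta\cap\Gamma$ and take $g\in\Delta$ with $n(g)>0$. Each element of
$\Gamma'g$ has a fixed point in $\tM$ and is determined by it. These points lie over
$\Fix(f^{n(g)})$, so they form finitely many $\Gamma'$-orbits. Hence $\Gamma'g$
consists of finitely many $\Gamma'$-conjugacy classes and has finite image in
$\Delta/[\Delta,\Delta]$. Therefore $[\Delta,\Delta]$ has finite index in $\Gamma'$,
and $\Gamma$ is virtually nilpotent. \qed

\subsection{Proof of Proposition \ref{nilpotent}}
We keep the notation of Section \ref{sec:group} and fix a lift $\tf$ of $f$. The
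group $\Gamma$ is finitely generated, torsion-free and nilpotent. So it is a lattice
in a simply connected nilpotent group $N$, and $M'=\Gamma\backslash N$ is homotopy
equivalent to $M$. In particular $\dim N=d$. Let $L$ be the automorphism of $N$ with
$L(\gamma)=\tf\gamma\tf^{-1}$.

Manning's argument \cite{M} shows that $L$ is hyperbolic. Indeed, passing to a double
cover we may assume that $E^u$ is orientable. Then the Lefschetz formula gives
$\#\Fix(f^n)=|\det(I-L^n)|$. This number is bounded above and below by positive
multiples of $e^{nh_{top}(f)}$ for large $n$, which is impossible if $L$ has an
eigenvalue of modulus one.

An {\em $i$-model} consists of the following data:
\begin{itemize}
\item a triangular map $F(x)=L(x)\psi(x)$ and a term $K=K_s$ of its series such that
$\psi(xk)=\psi(x)$ for $k\in K$;
\item a smooth family of subalgebras $\hh_b$ of the Lie algebra $\kk$ of $K$,
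parametrized by $b\in B=\Gamma\backslash N/K$;
\item a smooth surjective submersion $q:N\to X_i$ such that $q\gamma=\gamma q$ for
$\gamma\in\Gamma$ and $qF=\tf q$, whose fibers are the cosets $xH_{\pi(x)}$.
\end{itemize}
Here $H_b=\exp\hh_b$, and $\pi$ denotes the projection of $N$ or $M'$ to $B$. We let
$\hG$ act on $N$ with $\tf$ acting as $F$, so that $q$ is equivariant.

A $0$-model is given by $F=L$ and $H_b=K=N$. In an $r$-model, $q$ is a surjective
submersion $N\to X_r\cong\tM$ with connected fibers between manifolds of equal
dimension. It is then a diffeomorphism, and it gives the required conjugacy. So it
suffices to construct an $(i+1)$-model from an $i$-model, for $i<r$.

Let $f'$ and $f_B$ be the maps induced by $F$ on $M'$ and $B$. Since $f'$ is Anosov
with constant periodic exponents, Lemmas \ref{basic} and \ref{extreme} apply to it.
The cosets $xH_{\pi(x)}$ and their projections will be called {\em leaves}. For
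$v\in\kk$ and $b=\pi(x)$ we have
$$F(x\exp v)=F(x)\exp(L_bv),\qquad\text{where }\ L_b=\Ad_{\psi(x)}^{-1}\circ L .$$
We regard $\hh\subset\kk$ as smooth cocycles over $f'$ with the action $L_b$.

\medskip\noindent{\bf Step 1.} {\em We may assume that every continuous function on
$M'$ which is constant on the leaves is constant on the fibers of $\pi$.}

Suppose that some such function is not constant on a fiber, and hence on an open set
of fibers. We show that $K$ can be decreased, which can happen only finitely many
times. The fiber through $\Gamma x$ is identified with $(\Gamma\cap K)\backslash K$ by
$k\mapsto\Gamma kx$, and the leaves in it become the orbits of $xH_{\pi(x)}x^{-1}$.
By Green's criterion \cite{AGH}, these orbits are dense unless
\begin{equation}\label{char}
\xi\circ\Ad_x\ \text{ vanishes on }\ \hh_{\pi(x)}
\end{equation}
for some nonzero rational $\xi\in\V=(\kk/[\kk,\kk])^*$. By Baire's Theorem, one such
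$\xi$ satisfies \eqref{char} on an open subset of $N$.

The bundle $M'\times\V$ with the action $\zeta\mapsto\zeta\circ L_b^{-1}$ is a smooth
cocycle. It has an invariant flat connection whose parallel sections over $N$ are the
maps $x\mapsto\zeta\circ\Ad_x$. Let $\U_0$ be the kernel of the restriction morphism
$\V\to\hh^*$, and let $\U_{l+1}$ be the kernel of the second fundamental form
$\U_l\to T^*M'\otimes(\V/\U_l)$. By Lemma \ref{basic}(c) these are smooth invariant
subbundles. They stabilize at a parallel subbundle which contains every local
parallel section of $\U_0$. Hence $\xi$ satisfies \eqref{char} for all $x\in N$.

The rational $\xi$ with this property form a nonzero $\Q$-vector space, invariant
under $L$ and under the unipotent group $\Ad\Gamma$. Its $\Gamma$-fixed vectors form a
nonzero $L$-invariant subspace, and they are fixed by $N$ since $\Gamma$ is Zariski
dense. Their common kernel defines a rational $L$-invariant subgroup $K'\subsetneq K$
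containing $[N,K]$ and all $H_b$. We replace $K$ by $K'$, and the series by
$K_0,\dots,K_s,K',[N,K'],[N,[N,K']],\dots$

\medskip\noindent{\bf Step 2.} {\em There are a continuous function
$\sigma:N\to\R^{m_i}$ and a continuous map $h:\tM\to N$ such that
$(q,\sigma):N\to X_{i+1}$ and $h$ are $\hG$-equivariant, and}
\begin{equation}\label{semi}
q\circ h=q_i,\qquad\sigma\circ h=u_i .
\end{equation}

Every continuous $\hG$-equivariant map from $N$ or $\tM$ to $X_j$ has a unique
continuous $\hG$-equivariant lift to $X_{j+1}$. Indeed, by \eqref{action} and a
partition of unity, $\Gamma$-equivariant lifts exist. They form a complete space in
the uniform metric, and $\tf$ acts on this space by a bijection that multiplies
distances by $e^{\chi_j}\ne1$. This gives $\sigma$. By \cite{F}, there is a
$\Gamma$-equivariant semiconjugacy from $\tf$ to $L$, and by \cite{F,M} there is a
$\Gamma$-equivariant conjugacy from $F$ to $L$. This gives $h$. Finally,
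\eqref{semi} follows from uniqueness, applied successively for $j=0,\dots,i$.

\medskip\noindent{\bf Step 3.} {\em After a change of the coordinate $a$ by a linear
map depending smoothly on $y$, formula \eqref{action} becomes
\begin{equation}\label{action2}
g(y,a)=\bigl(gy,\;\mu^{n(g)}a+c_g(y)\bigr),\qquad a\in\KK,
\end{equation}
where either $\KK=\R$ and $\mu\in\R$, or $\KK=\C$ and $\mu\notin\R$.}

As in \cite{L2,GKS}, we differentiate a Lipschitz function and then improve the
regularity of its derivative. We first have to find a direction in which $\sigma$ is
Lipschitz and not constant. We assume that $\chi=\chi_i>0$; otherwise time should be
reversed in this step. For $z\in H_b$ put
$$\|z\|_b=\sup\,\{\,|\sigma(xz)-\sigma(x)|:\ \pi(x)=b\,\}.$$
The expression under the supremum is $\Gamma$-invariant. So $\|z\|_b$ is finite and
continuous in $(b,z)$. It is symmetric and subadditive in $z$, and
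\begin{equation}\label{scale}
\|\exp L_bv\|_{f_B(b)}=e^\chi\,\|\exp v\|_b ,\qquad \|\exp v\|_b\le C(1+|v|).
\end{equation}

Let $J_b$ be the identity component of the closed subgroup $\{\|z\|_b=0\}$. It is
normal in $H_b$, by the Mautner phenomenon. Indeed, $\|\cdot\|_b$ descends to
$H_b/J_b$, where the base point is an isolated zero. If $z$ is close to $e$, this
function has a small constant value on the connected orbit $J_bzJ_b$. So the orbit
cannot cross a fixed small sphere around the base point, and it is bounded. The action
is polynomial in Mal'cev coordinates, so the orbit is a point and $z$ normalizes
$J_b$.

The Lie algebras of the groups $J_b$ form a closed invariant subset of $\hh$. By
ergodicity and Lemma \ref{basic}(b), they agree for a.e.\ $b$ with the fibers of a
continuous invariant subbundle $\jj$. By continuity, $\jj_b$ is an ideal for every
$b$, and $\sigma(x\exp v)$ depends only on the class of $v$ in $\hh/\jj$. In
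particular, \eqref{scale} holds for $v\in\hh/\jj$.

The cocycle $\hh/\jj$ has no exponent smaller than $\chi$. Indeed, for a vector $v$
with such an exponent, iterating \eqref{scale} gives $\|\exp tv\|_b=0$ for all $t$.

Suppose that $\chi$ is not an exponent either, so that all exponents of $\hh/\jj$
exceed $\chi+3\e$ for some $\e>0$. The bundle $(T\G_i)^\chi$ projects onto $Q_i$. So
there is a $C^1$ curve $p(t)$ in $\tM$, tangent to this bundle, on which $u_i$ is not
constant. By \eqref{semi}, $h(p(t))=x\,z(t)$, where $x=h(p(0))$ and
$z(t)\in H_{\pi(x)}$. If $|t-t'|\le e^{-(\chi+\e)n}$, then $\tf^np(t)$ and
$\tf^np(t')$ are at a bounded distance, and so are their images under $h$. This means
that the $n$-th iterate of the vector $\log(z(t)^{-1}z(t'))\in\hh$ is bounded. Its
class in $\hh/\jj$ is therefore $O(e^{-(\chi+2\e)n})$. Thus $z(t)$ modulo $\exp\jj$ is
H\"older with exponent greater than one, and so it is constant. Then
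$u_i(p(t))=\sigma(xz(t))$ is constant, a contradiction.

So $(\hh/\jj)^\chi\ne0$. Let $\kk_j$ be the Lie algebra of $K_j$, and take the largest
$j$ for which the image of $\hh^\chi\cap\kk_j$ in $\hh/\jj$ is nonzero. This image is
a subquotient of the constant cocycle $\kk_j/\kk_{j+1}$, so it is constant by
Lemma~\ref{basic}(c). Hence the complexification of $\hh/\jj$ has a continuous nowhere
zero section $v$ over $B$ with $L_bv(b)=e^\chi\omega\,v(f_Bb)$, where $|\omega|=1$.

For $|\zeta|=1$ put $v_\zeta=\operatorname{Re}(\zeta v)$, lifted continuously to
$\hh$. Iterating \eqref{scale} gives $\|\exp tv_\zeta\|_b\le C|t|$. The flows
$x\mapsto x\exp(tv_\zeta(\pi x))$ preserve Haar measure. So the derivative
$$\Psi(x,\zeta)=\frac d{dt}\Big|_{t=0}\sigma(x\exp tv_\zeta)$$
exists a.e.\ and is bounded. It does not vanish a.e., by the definition of $\jj$. It
satisfies
$$\Psi(\gamma x,\zeta)=R_\gamma(qx)\Psi(x,\zeta),\qquad
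\Psi(Fx,\omega\zeta)=R_{\tf}(qx)\Psi(x,\zeta).$$

Let $Q'=\Gamma\backslash(N\times\R^{m_i})$ be the conformal cocycle over $f'$ defined
by the linear parts of \eqref{action} at $y=q(x)$. Take a nonzero Fourier coefficient
$\Psi_l(x)$ of $\Psi$ in $\zeta$, and put $\mu=e^\chi\omega^l$. The formula
$z\mapsto\operatorname{Re}(z\Psi_l(x))$ defines a nonzero measurable morphism from the
constant cocycle $(\C,\mu)$ to $Q'$. The only exponent of $\Hom(\C,Q')$ is zero, so
this morphism is smooth by Lemmas \ref{basic}(b) and~\ref{extreme}. Its derivative
along the leaves is a morphism $\hh\to\Hom(\C,Q')$, and so it vanishes. Thus $\Psi_l$
is a smooth function of $q(x)$. Composing this function with $q_i$, we obtain a
nonzero smooth morphism $(\C,\mu)\to Q_i$ over $f$, which in the frame of
Lemma~\ref{leafspace} depends only on $y\in X_i$. Since $Q_i$ is simple, this morphism
is onto. Its kernel is constant, and the quotient has no nontrivial invariant
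subspace. This gives \eqref{action2}.

\medskip\noindent{\bf Step 4.} {\em There are smooth functions $u:N\to\KK$ and
$\phi_0:B\to\KK$, and a smooth family of linear maps $\eta_0(b):\hh_b\to\KK$, such
that for $\gamma\in\Gamma$, $b=\pi(x)$ and $v\in\hh_b$,}
\begin{equation}\label{u}
\begin{aligned}
u(\gamma x)&=u(x)+c_\gamma(qx),\\
u(Fx)&=\mu\,u(x)+c_{\tf}(qx)+\phi_0(b),\\
u(x\exp v)&=u(x)+\eta_0(b)v .
\end{aligned}
\end{equation}

We denote the derivative along the leaves by
$\partial w(x)v=\frac d{dt}\big|_{t=0}w(x\exp tv)$, $v\in\hh_{\pi(x)}$. A partition of
unity gives a smooth $u'$ satisfying the first equation. By \eqref{action2}, the
function $\phi=u'\circ F-\mu u'-c_{\tf}\circ q$ and the leafwise form
$\eta=\partial u'$ descend to $M'$. They satisfy
\begin{equation}\label{cohom}
f'^*\eta-\mu\eta=\partial\phi .
\end{equation}
Subtracting from $u'$ a smooth function $w$ on $M'$ replaces $\phi$ by
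$\phi-(w\circ f'-\mu w)$ and $\eta$ by $\eta-\partial w$. We have to choose $w$ so that
both depend only on $\pi(x)$.

We descend the tower $M'=M_t\to\dots\to M_s=B$, using two-sided sums of Fourier
components as in \cite{V}. Suppose that $\phi$ and $\eta$ are defined on $M_{j+1}$,
$j\ge s$. The structure torus of $M_{j+1}\to M_j$ is central and preserves the fibers
of $\pi$, so its action commutes with $\partial$. Write $\phi=\sum\phi_\bk$ and
$\eta=\sum\eta_\bk$ according to the characters $\bk$ of this torus. Then
$(\phi\circ f'^n)_\bk=\phi_{\bk_n}\circ f'^n$, where $(\bk_n)$ is the orbit of $\bk$
under a hyperbolic integer matrix. For $\bk\ne0$ and any $l$ and $T$,
\begin{equation}\label{fourier}
\|(\phi\circ f'^n)_\bk\|_{C^l}+\|((f'^n)^*\eta)_\bk\|_{C^l}
\le C_{l,T}\;e^{C_l|n|}\,|\bk_n|^{-T}.
\end{equation}
The norms $|\bk_n|$ grow exponentially in both directions. Moreover, there is $c>0$,
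independent of $\bk$, such that $|\bk_n|\ge ce^{c|n|}|\bk|$ either for all $n\ge0$ or
for all $n\le0$.

For $\bk\ne0$ the series
$$\sum_{n\in\Z}\mu^{-n-1}(\phi\circ f'^n)_\bk$$
converges in $C^\infty$. By \eqref{cohom} its leafwise derivative telescopes to zero.
By Step~1 the sum is constant on the fibers of $\pi$, and as $\bk\ne0$ it vanishes. So
we can put
$$w_\bk=-\sum_{n\ge0}\mu^{-n-1}(\phi\circ f'^n)_\bk
=\sum_{n<0}\mu^{-n-1}(\phi\circ f'^n)_\bk .$$
Applying \eqref{fourier} to the sum along which $|\bk_n|$ grows uniformly, we get
$\|w_\bk\|_{C^l}=O(|\bk|^{-T})$ for all $l$ and $T$. Hence $w=\sum_{\bk\ne0}w_\bk$ is a
smooth $\KK$-valued function, and $w\circ f'-\mu w=\sum_{\bk\ne0}\phi_\bk$. By
\eqref{cohom}, the form $\eta'=\sum_{\bk\ne0}\eta_\bk-\partial w$ satisfies
$f'^*\eta'=\mu\eta'$. Thus $\eta'_\bk=\mu^{-n}((f'^n)^*\eta')_\bk$, which tends to zero
by the estimate \eqref{fourier} for $\eta'$. So $\eta'=0$, and after subtracting $w$
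both $\phi$ and $\eta$ are defined on $M_j$. On reaching $B$ we obtain \eqref{u}.

\medskip\noindent{\bf Step 5.} {\em Construction of the $(i+1)$-model.}

By \eqref{u}, $\eta_0$ is a morphism from $\hh$ to the constant cocycle $(\KK,\mu)$,
and $\exp v\mapsto\eta_0(b)v$ is a homomorphism on $H_b$. The image of $\eta_0$ is a
constant invariant subspace, so it is $0$ or $\KK$. Suppose that it is $0$. Then $u$ is
constant on the leaves. So is $\sigma$, which is the limit of the iterates of $u$ under
the contraction from Step~2. By \eqref{semi}, $u_i$ is then constant on the leaves of
$\G_i$, which is false. Hence each $\eta_0(b)$ is onto.

Choose a smooth section $v$ of $\hh$ over $B$ with $\eta_0(f_Bb)\,v(f_Bb)=-\phi_0(b)$,
and put
$$F_1(x)=F(x)\exp v(f_B\pi(x)).$$
The new factor lies in $K$ and depends only on $\pi(x)$. So $F_1$ satisfies
\eqref{triangular} for the same series, and its nonlinear part is still
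$K$-invariant. We have $qF_1=qF=\tf q$, and by \eqref{u}
$$u(F_1x)=u(Fx)-\phi_0(\pi x)=\mu\,u(x)+c_{\tf}(qx).$$
Thus $(q,u):N\to X_{i+1}$ is equivariant when $\tf$ acts on $N$ as $F_1$. By the last
equation in \eqref{u}, it is a surjective submersion whose fibers are the cosets of the
subgroups $\exp(\ker\eta_0(b))$. This is an $(i+1)$-model. The proofs of
Proposition~\ref{nilpotent} and Theorem~\ref{main} are complete. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{top}]
By Theorem \ref{main} and \cite{F,M}, a lift of $f$ to a finite normal cover is
topologically conjugate to the linear part $L$ of a triangular diffeomorphism, and $L$
has the same exponents as $f$. The deck group is finite and normalized by the lift, so
it commutes with a power of the lift. A homeomorphism commuting with a hyperbolic
nilmanifold automorphism is affine \cite{Wal}. Hence the conjugacy takes the deck
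group to a finite group of affine maps acting freely. The quotient by this group is an
infranilmanifold, and $L$ descends to it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tori}]
No cover is needed, and $N=\R^d$. Condition \eqref{triangular} persists when an
admissible series is refined, so we may assume that $L$ is irreducible on each
$K_j/K_{j+1}$. In a basis of $\Z^d$ adapted to this series, $F$ has the stated form up
to an additive constant in the first coordinate. Since $L_1-I$ is invertible, this
constant is removed by a translation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{eigen}]
For the first statement it suffices to show that $\Gamma=\pi_1(M)$ is nilpotent. Let
$\Gamma^0$ be its largest nilpotent normal subgroup, viewed as a lattice in $N$.
Conjugation by $g\in\hG$ on $\Gamma^0$ defines an automorphism $L_g$ of the Lie algebra
of $N$. If $n(g)=n\ge1$, then $g$ has a fixed point, and Proposition~\ref{nilpotent}
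applies to the diffeomorphism of $\tM/\Gamma^0$ induced by $g$. So $L_g$ has the
eigenvalues of $\Lambda^n$. Thus
$$\tr(L_\gamma L_{\tf}^n)=\tr(L_{\tf}^n)\qquad
\text{for all }\gamma\in\Gamma\text{ and }n\ge1 .$$
The identity is a linear combination of positive powers of $L_{\tf}$, so
$\tr L_\gamma=d$ for all $\gamma$. Hence all $L_\gamma$ are unipotent. By Kolchin's
Theorem, applied to the quotients of the lower central series of $N$, the group
$\Gamma^0$ lies in a term of the upper central series of $\Gamma$. This term has finite
index, so by Baer's Theorem a term of the lower central series of $\Gamma$ is finite.
As $\Gamma$ is torsion-free, it is nilpotent.

Now $f$ is conjugate to a triangular diffeomorphism whose linear part has the
characteristic polynomial of $\Lambda$. If this polynomial is irreducible over $\Q$,
the only admissible series is $N\supset\{e\}$. Then $N$ is abelian and $\psi$ is
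constant, so the triangular diffeomorphism is a hyperbolic affine map of $\T^d$. It is
conjugate to its linear part by a translation.
\end{proof}

\end{document}
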